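\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,booktabs,enumitem,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mst}{\operatorname{mst}}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\comp}{\operatorname{comp}}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ALG}{\textsc{SubcubicTour}}

\begin{document}
\title{Approximating half-integral TSP by subcubic subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We round any half-integral solution $x$ of the subtour relaxation of metric TSP, in deterministic polynomial time, to a tour of cost at most $\frac43c(x)+\frac43(c(x)-\mst)$, where $\mst$ is the cost of a minimum spanning tree. The factor therefore tends to the conjectured $4/3$ as $\mst/c(x)$ tends to one, which is the regime where the classical analysis gives only $3/2$. The proof rests on a structure theorem: every $4$-regular $4$-edge-connected multigraph has a $2$-edge-connected spanning subgraph with at most three edges in each cut of any given laminar family of minimum cuts. Our bound also contains the $4/3$ theorem of Jin, Klein, and Williamson for cycle cut instances. Combined with the classical algorithm, it lowers the ratio for all half-integral instances from $1.49776$ to $10/7$.
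\end{abstract}
\maketitle

\section{Introduction}

The best published ratio for the half-integral Traveling Salesperson Problem (TSP) is the $1.49776$ of Klein and Taziki~\cite{KT}, while the conjectured value is $4/3$. We prove the factor $4/3$ up to an error term controlled by the gap between the subtour value and the minimum spanning tree.

In metric TSP we are given a metric $c$ on a set $V$ of $n\ge3$ points, and we seek a cheapest Hamiltonian circuit. It suffices to find a \emph{tour}, that is, a connected multigraph on $V$ with even degrees, since shortcutting does not increase cost. The subtour relaxation~\cite{DFJ} minimizes $c(x):=\sum_ec_ex_e$ subject to
\begin{equation}\label{eq:lp}
x\ge0,\qquad x(\delta(v))=2\quad(v\in V),\qquad
x(\delta(U))\ge2\quad(\varnothing\ne U\subsetneq V).
\end{equation}
A solution is \emph{half-integral} if its entries lie in $\{0,\frac12,1\}$. We write $\mst$ for the minimum cost of a spanning tree on $V$.

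Wolsey~\cite{Wol} showed that the algorithm of Christofides~\cite{Chr} and Serdyukov~\cite{Ser} finds a tour of cost at most
\begin{equation}\label{eq:wolsey}
\mst+\tfrac12c(x)\le\tfrac32c(x)
\end{equation}
for every solution $x$ of \eqref{eq:lp}. The $4/3$ conjecture (see~\cite{Goe}) asserts that a tour of cost at most $\frac43c(x)$ always exists. For general metrics, $3/2$ has been lowered only by a minute constant~\cite{KKO22,GKL}.

Much more is known for graphic metrics. M\"omke and Svensson~\cite{MS} corrected parity by both deleting and doubling edges, and Mucha~\cite{Muc} sharpened their analysis to $13/9$. Seb\H{o} and Vygen~\cite{SV} reached $7/5$. Gupta, Sohrabi, and Tun\c{c}el~\cite{GST} recently obtained $89/64$ by letting the deletions disconnect the graph and paying to reconnect it. We take this idea as our starting point and apply it with arbitrary costs.

Half-integral solutions are the main test case for arbitrary costs, because Schalekamp, Williamson, and van Zuylen~\cite{SWZ} conjectured that they attain the integrality gap. Karlin, Klein, and Oveis Gharan~\cite{KKO20} first went below $3/2$ for them, with $1.49993$. This was improved in~\cite{GLL} and then in~\cite{KT}. Substantially smaller ratios are known for special supports: $4/3$ for triangle points~\cite{BC}, $10/7$ for square points~\cite{BS}, and $4/3$ for half-integral \emph{cycle cut} instances~\cite{JKW}; see also~\cite{JKW26}. In a cycle cut instance, every set $U$ with $x(\delta(U))=2$ and $|U|\ge2$ splits into two sets whose cuts also have value two. For the easier problem of finding a $2$-edge-connected multigraph, Carr and Ravi~\cite{CR} proved $4/3$ for all half-integral solutions.

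Our results are the following; see also Table~\ref{tab:results}.
\begin{enumerate}
\item The support of a half-integral solution contains a $2$-edge-connected spanning subgraph that is subcubic at every level of its hierarchy of minimum cuts.
\item Every half-integral solution can be rounded to a tour of cost at most $\frac43c(x)+\frac43(c(x)-\mst)$, with no assumption on its support. The leading factor $4/3$ is optimal.
\item The better of this tour and the Christofides--Serdyukov tour costs at most $\frac{10}7c(x)$.
\end{enumerate}
We do not prove the $4/3$ conjecture for all half-integral instances. Section~\ref{sec:discussion} identifies the missing step.

\begin{table}[t]
\small
\caption{Tour cost divided by $c(x)$, for half-integral $x$. Pieces are defined in Section~\ref{sec:overview}.}\label{tab:results}
\begin{tabular}{@{}lll@{}}
\toprule
Instances & Earlier bound & This paper\\
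\midrule
$\mst\ge(1-\varepsilon)c(x)$ & $\min\{1.49776,\ 3/2-\varepsilon\}$ \cite{KT,Wol} & $\frac43(1+\varepsilon)$\\
Costs constant inside each piece & $1.49776$ \cite{KT} & $4/3$\\
Cycle cut instances & $4/3$ \cite{JKW} & $4/3$\\
All instances & $1.49776$ \cite{KT} & $10/7$\\
\bottomrule
\end{tabular}
\end{table}

\section{An Overview of Our Techniques}\label{sec:overview}

Fix a half-integral solution $x$, and let $G=(V,E)$ have $2x_e$ copies of each edge $e$. Then $G$ is $4$-regular and $4$-edge-connected, all its cuts are even, and $c(E)=2c(x)$. Graphs may have parallel edges, and loops created by contraction are discarded. For a subgraph or edge set $H$, let $d_H(A)$ be the number of its edges with exactly one end in $A$. Call $A$ \emph{tight} if $d_G(A)=4$.

\subsection{Subcubic subgraphs}
Fix a root $r$. A \emph{hierarchy} is an inclusionwise maximal laminar family $\cL$ of tight subsets of $V\setminus\{r\}$. It contains $V\setminus\{r\}$ and all singletons in that set. Similar decompositions are used in~\cite{KKO20,GLL,JKW}.

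\begin{theorem}[Structure theorem]\label{thm:structure}
Let $G$ be a $4$-regular $4$-edge-connected multigraph with root $r$ and hierarchy $\cL$. In polynomial time one can find a $2$-edge-connected spanning subgraph $H$ of $G$ with $d_H(r)=3$ and
\[
d_H(S)\le3\qquad(S\in\cL).
\]
\end{theorem}

The subgraph $H$ does not depend on the costs. The proof summarizes the interior of each tight set by a pairing of its four boundary edges. This reduces the theorem to one level of the hierarchy, where we grow $H$ by directed ears.

\subsection{Paying for reconnection}
The \emph{children} of a nonsingleton $S\in\cL$ are the maximal members of $\cL$ properly contained in $S$. The \emph{piece} $G_S$ arises from $G$ by contracting each child to a vertex and contracting $V\setminus S$ to a vertex $\rho$. Let $E_S$ be the edge set of $G_S-\rho$. The sets $E_S$, together with $\delta_G(r)$, partition $E$. By maximality of $\cL$ and parity,
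\begin{equation}\label{eq:six}
\text{every cut of $G_S$ with at least two vertices on each side has at least six edges.}
\end{equation}

For $t\ge0$, let $\mathcal P_S(t)$ be the partition of $G_S-\rho$ into the components formed by its edges of cost at most $t$. Let $N_S(t)$ count the parts that are neither a single vertex nor all of $G_S-\rho$. The graph $G_S-\rho$ is connected, since each of its components sends at least four edges to $\rho$. Hence the following quantities are finite:
\[
\nu_S:=\int_0^\infty N_S(t)\,dt,\qquad \nu:=\sum_S\nu_S .
\]

As in~\cite{MS}, we sample an even subgraph of $H$ that contains each edge with probability $2/3$. We then connect its components with doubled edges. A budget of $\frac43c(x)$ allows $\frac23c_e$ for each edge of $G$, so the edges outside $H$ must pay for the reconnection. At a tight set they pay in full, because $H$ has at most three edges there. The only loss comes from the parts counted by $N_S(t)$.

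\begin{theorem}[Tour bound]\label{thm:main}
For every half-integral solution $x$ of \eqref{eq:lp} and every hierarchy, the deterministic polynomial-time algorithm \ALG{} returns a tour of cost at most
\[
\frac43c(x)+\frac23\nu\ \le\ \frac43c(x)+\frac43\bigl(c(x)-\mst\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $x$ be a half-integral solution of \eqref{eq:lp}.
\begin{enumerate}[label=(\roman*)]
\item Suppose that for every nonsingleton $S\in\cL$, either $S$ has two children or $c$ is constant on $E_S$. Then \ALG{} returns a tour of cost at most $\frac43c(x)$.
\item For arbitrary $c$, a tour of cost at most $\frac{10}7c(x)$ can be found in polynomial time.
\end{enumerate}
\end{corollary}

A cycle cut instance has a hierarchy in which every nonsingleton set has two children, so (i) contains the bound of~\cite{JKW}. The standard three-path examples have a half-integral solution of value $n$, have $\mst=n-1$, and need tours of cost $(\frac43-o(1))n$. Thus the leading factor in Theorem~\ref{thm:main} cannot be lowered.

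\subsection{Outline}
Section~\ref{sec:ports} reduces Theorem~\ref{thm:structure} to simple pieces, which are treated in Section~\ref{sec:ears}. Section~\ref{sec:components} bounds the number of components of a random even subgraph. Section~\ref{sec:algorithm} proves Theorem~\ref{thm:main} and its corollary. Appendix~\ref{app:reroute} proves the rerouting lemma used in Section~\ref{sec:ears}.

\section{Subcubic subgraphs from a hierarchy}\label{sec:ports}

A choice of \emph{ports} at a vertex $v$ of degree four is a partition of $\delta(v)$ into two pairs. A subset of $\delta(v)$ is \emph{admissible} if it meets both ports and is not all of $\delta(v)$. Thus the admissible sets are all triples and the four pairs with one edge in each port.

The next lemma is proved in Section~\ref{sec:ears}.

\begin{lemma}[Simple pieces]\label{lem:simple}
Let $G$ be a simple $4$-regular graph with $d_G(W)\ge6$ whenever $2\le|W|\le|V(G)|-2$. Let ports be given at every vertex other than $r$. Then ports can be chosen at $r$ so that the following holds. For every admissible $Z\subseteq\delta_G(r)$, there is a $2$-edge-connected spanning subgraph $H$ with $\delta_H(r)=Z$ and with $\delta_H(v)$ admissible for every $v$. The ports and the subgraph can be found in polynomial time.
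\end{lemma}

Theorem~\ref{thm:structure} is the case $|Z|=3$ of the following statement.

\begin{proposition}\label{prop:induction}
Let $G,r,\cL$ be as in Theorem~\ref{thm:structure}. There are ports at $r$ such that, for every admissible $Z\subseteq\delta_G(r)$, some $2$-edge-connected spanning subgraph $H$ satisfies $\delta_H(r)=Z$ and $d_H(S)\le3$ for all $S\in\cL$.
\end{proposition}

\begin{proof}
We use induction on $|V|$. If $|V|=2$, choose any ports and take $H=(V,Z)$.

Otherwise let $A_1,\dots,A_k$ be the children of $V\setminus\{r\}$, and let $G_0$ be the corresponding piece. Apply the induction hypothesis to $G_i:=G/(V\setminus A_i)$, rooted at the contracted vertex, with the members of $\cL$ contained in $A_i$. This gives ports on $\delta_G(A_i)$, which we regard as ports at the vertex $A_i$ of $G_0$.

We claim that the conclusion of Lemma~\ref{lem:simple} holds for $G_0$.

\smallskip\noindent\textbf{Case 1: $k\ge3$.}
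The ends of two parallel edges would violate \eqref{eq:six}. So $G_0$ is simple, and the lemma applies.

\smallskip\noindent\textbf{Case 2: $k=2$.}
Here $G_0$ is a triangle with every edge doubled. Let the ports at $r$ be its two pairs of parallel edges. If $|Z|=2$, take $Z$ and both $A_1A_2$ edges. If $|Z|=3$, say that $Z$ has only one edge $s$ at $A_2$. At most one $A_1A_2$ edge shares a port of $A_2$ with $s$. Take $Z$ and an $A_1A_2$ edge that does not. In both situations the subgraph is $2$-edge-connected and admissible at each vertex.

\smallskip
Given $Z$, let $H_0\subseteq G_0$ be the subgraph from the claim. By induction, choose $H_i\subseteq G_i$ with root edges $\delta_{H_0}(A_i)$. Let $H$ be the union of the edge sets of $H_0,\dots,H_k$. It satisfies the degree bounds.

To see that $H$ is $2$-edge-connected, expand the sets $A_i$ one at a time and use the following fact. Suppose that $d_K(A)\le3$ and that both $K/A$ and $K/\bar A$ are $2$-edge-connected, where $\bar A:=V(K)\setminus A$. Then so is $K$. Indeed, each component of $K[A]$ or $K[\bar A]$ meets at least two edges of $\delta_K(A)$, so both graphs are connected. A cut that splits both $A$ and $\bar A$ therefore has two edges. Every other cut is a cut of one of the two contractions.
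\end{proof}

The ports are computed once from the bottom of the hierarchy upward, and the subgraphs once from the top downward. The construction therefore takes polynomial time.

\section{Ears in a simple piece}\label{sec:ears}

We now prove Lemma~\ref{lem:simple}.

\subsection{Port cycles}
Split every vertex other than $r$ into its two ports. The edges then form two cycles through $r$ and some further cycles. Define the ports of $r$ to be the pairs of edges at $r$ on these two cycles. After splitting $r$ as well, we have a disjoint union of cycles, which we call \emph{port cycles}.

Fix an admissible set $Z$. Orient each port cycle, directing the two at $r$ so that both arcs entering $r$ belong to $Z$. Every port now has one \emph{in-arc} and one \emph{out-arc}. The orientation of $G$ is Eulerian, so exactly $d_G(W)/2$ arcs leave any set $W$, and equally many enter it. These properties survive the reversal of any port cycle that avoids $r$.

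\begin{lemma}\label{lem:menger}
Every vertex $z\ne r$ has two internally disjoint directed paths to $r$.
\end{lemma}

\begin{proof}
If $zr$ is an arc, some path avoids it, because at least two arcs leave every nonempty proper set. Otherwise, by Menger's theorem, suppose that a vertex $v\notin\{z,r\}$ meets every path from $z$ to $r$. Let $W$ be the set reachable from $z$ without passing through $v$. All arcs leaving $W$ enter $v$, so $d_G(W)\le4$. Since $r,v\notin W$, this forces $W=\{z\}$. Then two parallel arcs go from $z$ to $v$, which is impossible.
\end{proof}

\subsection{The invariants}
We grow a subgraph $H$, starting from the single vertex $r$. Its vertices are \emph{reached} and its arcs are \emph{kept}. Every other arc is \emph{deleted} or \emph{undecided}. Initially the deleted arcs are those of $\delta_G(r)\setminus Z$. There is at least one, and they all leave $r$.

The \emph{residual graph} consists of the undecided arcs, with every reached vertex split into its two ports. A weak component of it is \emph{closed} if every port in it, including the ports of its unreached vertices, has both arcs undecided. A port is \emph{safe} if it contains a deleted arc or its out-arc is undecided. We maintain four invariants.
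\begin{enumerate}[label=(I\arabic*)]
\item $H$ is $2$-edge-connected or a single vertex.
\item If a port of a vertex $v\ne r$ has its out-arc deleted, then its in-arc is kept.
\item Every reached vertex $v\ne r$ has a safe port.
\item The residual graph has no closed component.
\end{enumerate}
They hold initially. For (I4), note that $G-r$ is connected and contains the head of a deleted arc. By (I2), both out-arcs of an unreached vertex are undecided.

\subsection{One step}
Suppose that some arc is undecided. By (I4), some port cycle has both decided and undecided arcs. Hence there is a port whose in-arc is decided and whose out-arc $a$ is undecided. Let $z$ be its vertex.
\begin{enumerate}[label=(S\arabic*)]
\item If $z$ is unreached, then the in-arc is deleted. Add to $H$ a \emph{double ear}: two directed paths from $z$ to reached vertices, starting with the two out-arcs of $z$, whose inner vertices are unreached and all distinct.
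\item If $z\ne r$ is reached and the in-arc is kept, delete $a$.
\item If $z=r$, or if $z$ is reached and the in-arc is deleted, add to $H$ a \emph{single ear}: a directed path or cycle that starts with $a$, ends at a reached vertex, and has only unreached inner vertices.
\end{enumerate}
The ears exist: stop the paths of Lemma~\ref{lem:menger} at their first reached vertex. All their arcs are undecided.

We will use the following observation.
\begin{equation}\label{eq:new}
\text{After a step, every closed component contains a port of a newly reached vertex.}
\end{equation}
Indeed, a closed component without such a port would already have been a closed component before the step. In particular, (S2) preserves (I4). For ears we need the next lemma, which is proved in Appendix~\ref{app:reroute}.

\begin{lemma}[Rerouting]\label{lem:reroute}
In (S1) and (S3), one can reverse some entirely undecided port cycles avoiding $r$, and then choose the ear, so that the following holds after the ear is added. Every closed component is a single port cycle of even length, and no two of its unreached vertices are adjacent. This takes polynomial time.
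\end{lemma}

Choose the ear in this way. Then, on each closed component, keep and delete arcs alternately along its port cycle. Each port of the cycle gets one kept arc and one deleted arc. Each unreached vertex on it joins $H$ by two edges to reached vertices. The other components are unaffected, so (I4) holds again.

\subsection{Proof of Lemma~\ref{lem:simple}}
Every step preserves (I1), since we only attach paths and cycles to $H$. It preserves (I2) by construction.

Consider (I3). An inner vertex of an ear still has an undecided out-arc. The vertex $z$ in (S1) has a deleted in-arc, and every port treated by alternation has a deleted arc. So newly reached vertices have safe ports. A safe port of a reached vertex $v\ne r$ remains safe, because its out-arc can later be kept only when its in-arc is deleted. Reversals affect only ports with both arcs undecided.

Each step decides an arc, so eventually all arcs are decided and all vertices are reached. By (I2), $H$ meets both ports of each $v\ne r$. By (I3), it omits an edge at each such $v$.

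It remains to check the root. The first step is of type (S1), and it keeps both arcs entering $r$. An arc of $Z$ leaving $r$ is kept by (S3). Hence $\delta_H(r)=Z$. \qed

\section{Components of a random even subgraph}\label{sec:components}

An edge set is \emph{even} if all its degrees are even. Let $H$ be $2$-edge-connected, and let $\odd(H)$ be its set of odd-degree vertices. By the theorem of Edmonds and Johnson~\cite{EJ} (see \cite[Chapter~29]{Sch}), the $\odd(H)$-join polytope is given by $0\le y\le1$ and
\[
y(D\setminus F)+|F|-y(F)\ge1\qquad(D\text{ a cut},\ F\subseteq D,\ |D\setminus F|\text{ odd}).
\]
As observed in~\cite{MS}, the constant vector $1/3$ lies in this polytope: either $|D\setminus F|\ge3$, or $|D\setminus F|=1$ and $F\ne\varnothing$. Taking complements of joins gives a random even set $C\subseteq E(H)$ with
\begin{equation}\label{eq:marginal}
\Pr[e\in C]=\tfrac23\qquad\text{for every edge }e.
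\end{equation}
Such a distribution, with polynomial support, can be computed in polynomial time~\cite{GLS}.

At a vertex of degree three, $C$ has degree $0$ or $2$ and expected degree $2$. It therefore always has degree $2$ there. Put $\psi(v):=1$ if $v$ has degree three, and $\psi(v):=2$ otherwise.

\begin{lemma}\label{lem:components}
Let $K$ be a $2$-edge-connected multigraph with at least two vertices, and let $C$ be any random even set in $K$ satisfying \eqref{eq:marginal}. The number $\comp(C)$ of components of $(V(K),C)$ satisfies
\[
\Ex[\comp(C)-1]\le\frac16\Bigl(\sum_{v\in V(K)}\psi(v)-2\Bigr).
\]
\end{lemma}

\begin{proof}
Suppose first that $K$ has no cut vertex, and fix an edge $e=st$. There is an ordering of the vertices from $s$ to $t$ in which every other vertex has an earlier and a later neighbor~\cite{LEC}. Let $L(v)$ and $R(v)$ be the sets of edges from $v$ to earlier and to later vertices, except that $e$ is placed in $L(s)$ and $R(t)$ instead. For every $v$, these two sets are nonempty and partition $\delta(v)$.

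In a component of $C$ that avoids $s$, the first vertex $v$ has $C\cap L(v)=\varnothing$. In a component that avoids $t$, the last vertex $v$ has $C\cap R(v)=\varnothing$. Since $L(s)=R(t)=\{e\}$, we obtain
\[
2\,\Ex[\comp(C)-1]\le\sum_v\Bigl(\Pr[C\cap L(v)=\varnothing]+\Pr[C\cap R(v)=\varnothing]\Bigr)-\frac23 .
\]
Each probability is at most $1/3$. If $v$ has degree three, one of the two sets has two edges and always meets $C$. So the term for $v$ is at most $\psi(v)/3$, as required.

In general, apply this bound to each block of $K$. The restriction of $C$ to a block is even, and $\comp(C)-1$ is additive over blocks. A cut vertex has degree at least four, so it has $\psi=2$ in $K$, and it contributes at most $2$ in each block. If there are $b$ blocks, the cut vertices are counted $b-1$ extra times in total. The sum of the bounds is thus at most $\frac16(\sum_v\psi(v)+2(b-1)-2b)$.
\end{proof}

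\section{Half-integral TSP using the \ALG{} Algorithm}\label{sec:algorithm}

The algorithm has four steps.
\begin{enumerate}
\item Form $G$ and a hierarchy $\cL$. A tight set that extends a given laminar family can be found by minimum-cut computations in its pieces.
\item Compute the subgraph $H$ of Theorem~\ref{thm:structure}, and a distribution of even sets $C\subseteq E(H)$ satisfying \eqref{eq:marginal}.
\item For each $C$ in the support and each nonsingleton $S\in\cL$, find a cheapest $F_S\subseteq E_S$ such that $(C\cap E_S)\cup F_S$ connects $G_S-\rho$. Add two copies of every $F_S$ to $C$.
\item Return the cheapest resulting multigraph.
\end{enumerate}
Each multigraph has even degrees. By induction on the hierarchy, it induces a connected graph on every $S\in\cL$. It also has edges at $r$, because $d_H(r)=3$. Hence it is a tour.

Write $X:=E\setminus E(H)$.

\begin{lemma}[Reconnection cost]\label{lem:reconnect}
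Every nonsingleton $S\in\cL$ satisfies
\[
\Ex[c(F_S)]\le\tfrac13\bigl(c(X\cap E_S)+\nu_S\bigr).
\]
\end{lemma}

\begin{proof}
Let $\kappa(t)$ be the number of components formed in $G_S-\rho$ by $C\cap E_S$ together with all edges of $E_S$ of cost at most $t$. Kruskal's algorithm gives $c(F_S)=\int_0^\infty(\kappa(t)-1)\,dt$.

Fix $t$ such that $\mathcal P:=\mathcal P_S(t)$ has at least two parts; otherwise $\kappa(t)=1$. Form $K$ from $H$ by contracting each part, viewed as a subset of $V$, and contracting $V\setminus S$ to $\rho$. Then $K$ is $2$-edge-connected, and $C$ gives an even set in $K$ satisfying \eqref{eq:marginal}.

The number $\kappa(t)$ counts the components of this even set after $\rho$ is removed. Since $d_H(S)\le3$, the vertex $\rho$ is either isolated, or has degree two and lies on a cycle. In the second case its removal does not change the number of components. The first case has probability $1/3$ if $d_H(S)=2$, and probability $0$ if $d_H(S)=3$. This probability equals $(\psi(\rho)-1)/3$, so Lemma~\ref{lem:components} gives
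\begin{equation}\label{eq:level}
\Ex[\kappa(t)-1]\le\frac16\Bigl(\sum_{A\in\mathcal P}\psi(A)-\psi(\rho)\Bigr).
\end{equation}

If $A$ is a single child of $S$, or $A=\rho$, then $d_H(A)\in\{2,3\}$, and so
\[
\psi(A)=4-d_H(A)=d_X(A).
\]
Each of the other $N_S(t)$ parts has $\psi(A)\le d_X(A)+2$. The quantity $\sum_{A\in\mathcal P}d_X(A)-d_X(\rho)$ is twice the number of edges of $X\cap E_S$ between different parts, and all these edges cost more than $t$. Therefore
\[
\Ex[\kappa(t)-1]\le\tfrac13\bigl(|\{e\in X\cap E_S:c_e>t\}|+N_S(t)\bigr).
\]
Integrating over $t$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:slack}
We have $\mst\le c(x)-\nu/2$.
\end{lemma}

\begin{proof}
Let $\tau_S=\int_0^\infty(|\mathcal P_S(t)|-1)\,dt$ be the minimum cost of a spanning tree of $G_S-\rho$. By \eqref{eq:six}, the number of edges of $E_S$ between different parts of $\mathcal P_S(t)$ is
\[
\frac12\Bigl(\sum_{A\in\mathcal P_S(t)}d_G(A)-4\Bigr)\ge2\bigl(|\mathcal P_S(t)|-1\bigr)+N_S(t).
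\]
These edges cost more than $t$, so integration gives $c(E_S)\ge2\tau_S+\nu_S$. The trees of all pieces and a cheapest edge at $r$ form a spanning tree on $V$. Its cost is at most
\[
\tfrac14c(\delta_G(r))+\tfrac12\sum_S\bigl(c(E_S)-\nu_S\bigr)\le\tfrac12c(E)-\tfrac12\nu=c(x)-\tfrac12\nu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:marginal} and Lemma~\ref{lem:reconnect}, the expected cost of the tour is at most
\[
\frac23c(E(H))+\frac23\bigl(c(X)+\nu\bigr)=\frac23c(E)+\frac23\nu=\frac43c(x)+\frac23\nu .
\]
The returned tour costs no more than this. Lemma~\ref{lem:slack} gives the second inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Under the assumption of (i), each $\mathcal P_S(t)$ consists of singletons or has just one part. Hence $\nu=0$.

For (ii), \eqref{eq:wolsey} and Lemma~\ref{lem:slack} bound the Christofides--Serdyukov tour by $\frac32c(x)-\frac12\nu$. The cheaper of the two tours costs at most
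\[
\frac37\Bigl(\frac43c(x)+\frac23\nu\Bigr)+\frac47\Bigl(\frac32c(x)-\frac12\nu\Bigr)=\frac{10}7c(x).\qedhere
\]
\end{proof}

Balancing a deletion-based tour against the Christofides--Serdyukov tour in this way goes back to~\cite{MS}.

\section{Discussion}\label{sec:discussion}

For half-integral solutions, minimum cuts cause no loss beyond $4/3$ in our analysis, however they are nested. The entire error term comes from the parts of $\mathcal P_S(t)$ whose cuts have six or more edges. These parts form a laminar family determined by the costs.

If $H$ could be chosen to omit two edges from each of these cuts as well, then \eqref{eq:level} would give Lemma~\ref{lem:reconnect} without the term $\nu_S$. Two edges in expectation would be enough. In particular, the $4/3$ conjecture for all half-integral solutions would follow from a distribution over the subgraphs of Theorem~\ref{thm:structure} that uses each edge with probability at most $2/3$. This would strengthen the theorem of Carr and Ravi~\cite{CR}. We have not been able to prove it.

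\appendix
\section{Rerouting an ear}\label{app:reroute}

We prove Lemma~\ref{lem:reroute}. As in Tutte's construction of nonseparating paths~\cite{Tut}, we reroute the ear through a component that it cuts off.

\subsection{Contacts and links}
Add any ear, with one path $P_1$ or two paths $P_1,P_2$. Let $Q$ be a closed component of the resulting residual graph. It is a union of entirely undecided port cycles. It avoids $r$, because both arcs entering $r$ are kept. We may thus reverse any of its port cycles, and doing so changes neither the ear nor the components.

A \emph{contact} is a port of a reached vertex that lies in $Q$. It has one in-arc and one out-arc in $Q$. A contact is \emph{old} if its vertex was reached before the ear was added, and \emph{new} otherwise. A new contact lies at an inner vertex of some $P_i$, and both arcs of $P_i$ at that vertex use the other port. We order the new contacts on each $P_i$ along that path. A \emph{link} is a directed path in $Q$ between two distinct contacts, with no contact in its interior.

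By \eqref{eq:new}, $Q$ has a new contact. It has at least two contacts, since otherwise its unreached vertices would form a nonempty set with only two boundary edges in $G$. The digraph $Q$ is Eulerian, and an Euler tour visits each contact exactly once. So the contacts can be ordered cyclically with a link from each to the next.

\subsection{Three moves}
Each of the following moves gives another valid ear for the same step.
\begin{enumerate}[label=(R\arabic*)]
\item A link goes from a new contact $a$ on $P_i$ to an old contact. Replace the part of $P_i$ after $a$ by the link.
\item A link goes from $a$ to $a'$, where $a<a'$ on the same path $P_i$. Replace the segment of $P_i$ between them by the link.
\item Move (R2) is unavailable, and there are links $a\to b$ and $b'\to a'$ with $a<a'$ on $P_1$ and $b'<b$ on $P_2$. Replace the segments $P_1[a,a']$ and $P_2[b',b]$ by the two links.
\end{enumerate}
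The links in (R3) are disjoint, because a common vertex would give a link from $a$ to $a'$.

We claim that each move decreases the number of arcs in closed components. A discarded segment starts at a port whose in-arc is still kept and whose out-arc is now undecided. Its inner vertices become unreached. Hence the whole segment lies in a component that is not closed.

Next, let $O$ be a component with at least one arc that was not closed before the move. It is disjoint from $Q$, so its arcs remain undecided and connected. It had a port with exactly one decided arc. Either this arc is still decided, or it belongs to a discarded segment, which is now joined to $O$. In both cases the component containing $O$ is not closed.

Thus no arc enters a closed component, while at least one arc of $Q$ becomes kept. This proves the claim.

\subsection{When no move is available}
For each closed component $Q$, we look for a move in the orientations obtained by reversing none, one, all but one, or all of its port cycles. Each test is a reachability computation. By the claim, after at most $|E(G)|$ moves none is available. We show that every remaining closed component $Q$ has the required form.

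Since (R1) is unavailable, the cyclic order of contacts shows that all contacts are new. Since (R2) is unavailable in $Q$ and in its reverse, the ear is double and
\begin{equation}\label{eq:across}
\text{every link has one end on $P_1$ and the other on $P_2$.}
\end{equation}
Since (R3) is unavailable in $Q$ and in its reverse, there are no links $a\to b$ and $b'\to a'$, with $a,a'$ on $P_1$, such that
\begin{equation}\label{eq:cross}
(a<a'\text{ and }b'<b)\quad\text{or}\quad(a'<a\text{ and }b<b').
\end{equation}
These conditions are symmetric in $P_1$ and $P_2$.

\smallskip\noindent\textbf{No two unreached vertices of $Q$ are adjacent.}
Suppose that $uv$ is an arc between two such vertices. Consider the unreached vertices that have a directed path to $v$ through unreached vertices. This set contains $u$ and $v$, and it misses at least two vertices of $G$. So at least three arcs enter it, and they come from three distinct contacts. Likewise, at least two arcs leave the set reachable from $v$ through unreached vertices, and they enter two distinct contacts.

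There is a link from each of the first three contacts to each of the last two, whenever the two contacts are different. Two of the first three lie on the same path, say $P_1$. By \eqref{eq:across}, the last two lie on $P_2$, and then all of the first three lie on $P_1$. Name them $a_1<a_2<a_3$ and $b_1<b_2$.

Some link $\beta\to a_2$ exists, and $\beta$ lies on $P_2$. If $\beta<b_2$, this link and $a_1\to b_2$ satisfy \eqref{eq:cross}. Otherwise $b_1<\beta$, and this link and $a_3\to b_1$ satisfy \eqref{eq:cross}. Both cases are impossible.

\smallskip\noindent\textbf{The component $Q$ is a single port cycle.}
Let $u$ be an unreached vertex of $Q$. Since $G$ is simple, its neighbors are four distinct contacts. By \eqref{eq:across}, its two in-neighbors $a,a'$ lie on the same path.

Suppose that the ports of $u$ lie on different port cycles. Reversing the one through $a'$ makes $a\to u\to a'$ a link. Then (R2) is available in this orientation of $Q$ or in its reverse, a contradiction. So both ports of $u$ lie on the same port cycle. Different port cycles of $Q$ can meet only at unreached vertices, and $Q$ is connected. Hence $Q$ is a single port cycle.

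\smallskip\noindent\textbf{Its length is even.}
By \eqref{eq:across}, the contacts along the cycle alternate between $P_1$ and $P_2$, so their number is even. Each unreached vertex contributes two further ports. This completes the proof of Lemma~\ref{lem:reroute}. \qed

\end{document}
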